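\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Proposition}
\def\d{{\mathrm{d}}}
\DeclareMathOperator{\sn}{sn}

\begin{document}
\title{\textbf{Cosmological milestones, causal diamonds,\\ and the extendibility of spacetime}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Divergent curvature at a cosmological milestone excludes a twice differentiable continuation of the metric, but it does not exclude a rougher one. For FRW big bangs with particle horizons, including the standard radiation and dust models, the existence of a merely continuous extension has remained an open question. We answer it for every scale factor given by a generalized power series. First, on the kinematical level, we show that no bang, crunch or rip admits a continuous extension unless it is asymptotically Milne, and we find the exact H\"older regularity with which each remaining milestone can be crossed. No symmetry, causality condition or field equation is imposed on the extension. The obstruction is the volume of nearly null causal diamonds, which measures a weighted average of $\rho+p$. Second, on the dynamical level, we dispense with the power series: the only FRW big bang that obeys the strong and dominant energy conditions and admits a continuous extension is that of the empty Milne universe.
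\end{abstract}

\section{Introduction}

Catto\"en and Visser~\cite{CV} used generalized power series to describe bangs, crunches, rips, sudden singularities and extremality events in a single framework. They determined which of these ``cosmological milestones'' are curvature singularities, and which of them respect the energy conditions. Here we ask whether spacetime can be continued past a milestone at all, and if so, how smoothly.

We consider $M=(0,t_1)\times\Sigma_k$ with the FRW metric
\begin{equation}
g=-\d t^2+a(t)^2h_k=a^2\,(-\d\zeta^2+h_k).
\end{equation}
Here $(\Sigma_k,h_k)$ is the complete simply connected three-space of curvature $k=0,\pm1$, the scale factor is smooth and positive, and $\zeta$ is conformal time. With $8\pi G_N=c=1$ and $H=\dot a/a$, the Friedmann equations are
\begin{equation}\label{fried}
\rho=3\Big(H^2+\frac k{a^2}\Big),\qquad
\rho+p=2\Big(\frac k{a^2}-\dot H\Big),\qquad
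\rho+3p=-6\,\frac{\ddot a}a .
\end{equation}

Geodesics and parallelly propagated curvature at the milestones were analysed in~\cite{FL,NY}. Rough extensions have been studied since Sbierski's work on the Schwarzschild solution~\cite{S1,S2}. For a big bang with $a\sim c_0t^{\eta_0}$, the known results are as follows.
\begin{itemize}
\item Milne-like models ($k=-1$, $\eta_0=1$, $c_0=1$) have continuous extensions~\cite{GL,L1}.
\item There is no continuous extension if $k=+1$ and $\eta_0\ge1$, or if $k=-1$ and either $\eta_0>1$, or $\eta_0=1$ and $c_0<1$~\cite{S4}. These models have no particle horizons. The analogous flat result~\cite{L2} concerns $t\to-\infty$.
\item With particle horizons ($0<\eta_0<1$) there is no Lipschitz extension~\cite{S3}. To our knowledge, continuous extensions have been excluded only under extra assumptions on the extension, such as symmetry~\cite{GL,GB}. In $1+1$ dimensions they do exist~\cite{GL}.
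\end{itemize}
There are also obstructions based on unbounded spatial expansion~\cite{CK,Mi,Gu}. They overlap with what we prove for rips, but they do not address a bang in which every direction collapses.

The closest work in method is that of Le~\cite{Le1,Le2}, who introduced the comparison of a diamond's volume with its duration as a test of extendibility. His diamonds have one tip on the boundary. His conclusions concern strongly causal extensions, and in the presence of particle horizons they require a Lipschitz metric and omit certain critical exponents. One difficulty is that the frame of a continuous extension may be arbitrarily boosted relative to the cosmic fluid. We overcome it by keeping both tips inside $M$ and testing \emph{all sub-diamonds} of a given diamond. Whatever the boost, some of these are nearly null, and their volume can be computed. This limit is in the spirit of Penrose's plane wave limit~\cite{Pe}. Relations between diamond volumes and energy conditions were studied in~\cite{GS,BGS}.

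The analysis has two parts.
\begin{itemize}
\item Kinematically, we derive a necessary condition for continuous extendibility that holds for an arbitrary scale factor. We then find the best possible regularity of an extension at every milestone. In this part $\rho$ and $p$ are only abbreviations, defined by (\ref{fried}).
\item Dynamically, we deduce inextendibility from inequalities on $\rho$ and $p$ alone.
\end{itemize}

\section{Kinematical analysis}
\subsection{Milestones and extensions}

\paragraph{Generic milestone:}
Reversing time if necessary, we place the milestone at the past end $t=0$. As in~\cite{CV}, a generic milestone has
\begin{equation}\label{series}
a(t)=c_0t^{\eta_0}+c_1t^{\eta_1}+\dots,\qquad \eta_0<\eta_1<\dots,\quad c_0>0,\quad c_i\ne0 .
\end{equation}
We read (\ref{series}) as an asymptotic expansion that terminates or has $\eta_i\to\infty$, and that may be differentiated term by term. It is assumed only in section~\ref{exact}.

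\paragraph{Extension:}
A \emph{$C^s$ extension through the milestone} is a smooth isometric embedding of $M$ in a four-manifold $\tilde M$ with a Lorentzian metric $\tilde g$ of class $C^s$, such that some smooth timelike curve in $\tilde M$ starts at a point outside $M$ and afterwards is a future-directed curve in $M$. In the language of~\cite{S2,S4}, the past boundary is non-empty. For non-integer $s$, $C^s$ is the local H\"older class $C^{\lfloor s\rfloor,s-\lfloor s\rfloor}$. Table~\ref{tab} shows the classification that we shall prove.

\begin{table}[ht]
\caption{Extendibility of the cosmological milestones (\ref{series}).}\label{tab}
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Milestone & Indices & Best extension\\ \hline\hline
Big rip & $\eta_0<0$ & none, not even $C^0$\\ \hline
Bang or crunch, not Milne-like & $\eta_0>0$ & none, not even $C^0$\\ \hline
Milne-like bang or crunch & $\eta_*$ the first exponent & $C^{s_*}$, $s_*=(\eta_*-1)/2$\\
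($\eta_0=1$, $k=-1$, $c_0=1$) & that is not an odd integer & \\ \cline{2-3}
 & all $\eta_i$ odd integers & smooth\\ \hline
Sudden singularity & $\eta_0=0$, $\eta_*$ the first & $C^{s_*}$, $s_*=\eta_*$\\
 & non-integer exponent & \\ \hline
Extremality or regular event & $\eta_0=0$, all $\eta_i$ integers & smooth\\ \hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Two known facts:}
Timelike curves are taken to be piecewise smooth, and $m$ is the Minkowski metric. We use the following results.
\begin{itemize}
\item[(A)] \emph{Boundary chart} (\cite[Proposition 2.2]{S2}, restated in~\cite[section 2]{S4}). Suppose that a globally hyperbolic spacetime $M$ has a $C^0$ extension with non-empty past boundary. Then $\tilde M$ has a chart $W=(-\epsilon_0,\epsilon_0)\times(-\epsilon_1,\epsilon_1)^3$ in which $|\tilde g_{\mu\nu}-m_{\mu\nu}|<10^{-3}$, and there is a Lipschitz function $f$ with the following properties. The graph $x^0=f(\vec x)$ lies in the past boundary and is achronal in $W$. The region $W_>=\{x^0>f(\vec x)\}$ lies in $M$, and $\partial_0$ is future-directed there.
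\item[(B)] \emph{One-connectedness} (\cite[Proposition 3.1 and its proof]{S4}; see also~\cite{GL}). For the metric $-\d\zeta^2+h_k$, with $\zeta$ in any open interval, any two future timelike curves with the same endpoints are homotopic through such curves. This property is conformally invariant, so it holds in $M$.
\end{itemize}
We put the origin of $W$ on the graph. By achronality, a future timelike curve in $W$ that starts in $W_>$ stays in $W_>$. The slices of constant $t$ are Cauchy surfaces, so $t\to0$ along any timelike curve in $W_>$ that descends to the graph.

\subsection{Diamonds near an extendible milestone}

For $x\ll y$ in $M$, let $\tau(x,y)$ be the supremum of the lengths of the timelike curves from $x$ to $y$, and put
\[
V(x,y)=\frac{24}{\pi}\,\mathrm{vol}\big(I^+(x)\cap I^-(y)\big).
\]
In Minkowski space $V=\tau^4$. We define the \emph{defect} of a pair $x_-\ll x_+$ by
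\begin{equation}\label{defect}
E(x_-,x_+)=\sup_{x\ll y}\frac{|V(x,y)-\tau(x,y)^4|}{\tau(x_-,x_+)^4},
\end{equation}
where $x$ and $y$ lie on some timelike curve from $x_-$ to $x_+$, endpoints included. The denominator refers to the outer diamond. This normalization will give an estimate that is uniform over all sub-diamonds.

Suppose now that a continuous extension exists. A \emph{vertical pair} consists of two points $x_\pm\in W_>$ with equal spatial coordinates and with $r=x_+^0-x_-^0>0$. We consider only pairs in a small fixed neighbourhood of the origin, so that the closed coordinate ball $\mathcal B$ of radius $3r$ about $x_-$ lies in a fixed compact subset of $W$.

\paragraph{Localization:}
We claim that the future timelike curves from $x_-$ to $x_+$ in $M$ are the same as those in $W$. The argument is the one used in~\cite{S1,S3}.

Such a curve in $W$ stays in $W_>\subset M$. It also stays in $\mathcal B$, because $|\d\vec x/\d x^0|<2$ along it. Conversely, by (B), any such curve in $M$ is joined to the vertical segment by a timelike homotopy. The set of homotopy parameters for which the curve lies in $W$ is non-empty and open. It is also closed, because these curves lie in the compact set $\mathcal B$. Hence every curve of the homotopy lies in $W$, which proves the claim.

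By concatenation, the same holds for the curves between any $x\ll y$ occurring in (\ref{defect}). Thus $\tau(x,y)$ and $V(x,y)$ can be computed in $\mathcal B$.

\paragraph{Comparison with constant metrics:}
Let $e$ be the Euclidean metric of the chart, and let $\omega$ be the supremum over $\mathcal B$ of the operator norm of $\tilde g-\tilde g(x_-)$. The constant Lorentzian metrics $m_\pm=\tilde g(x_-)\mp\omega e$ satisfy $m_+\le\tilde g\le m_-$ on $\mathcal B$ as quadratic forms. Put $\xi=y-x$ and $Q_\pm=-m_\pm(\xi,\xi)$.

Every timelike curve from $x$ to $y$ is $m_+$-timelike, and its $m_+$-length is at least its length. Hence $\tau^2\le Q_+$, and the diamond is contained in the $m_+$-diamond.

If $Q_->0$, every $m_-$-timelike curve from $x$ to $y$ also has slope less than $2$. It therefore lies in $\mathcal B$, is timelike, and has length at least its $m_-$-length. Hence $\tau^2\ge Q_-$, and the diamond contains the $m_-$-diamond.

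The volume elements of the three metrics agree up to factors $1+O(\omega)$. So both $V(x,y)$ and $\tau(x,y)^4$ lie between
\[
(1-C\omega)\max(Q_-,0)^2\qquad\hbox{and}\qquad(1+C\omega)\,Q_+^2 ,
\]
with $C$ an absolute constant. Since $Q_+-Q_-=2\omega|\xi|^2$ and $|\xi|\le3r$, this interval has length $O(\omega r^4)$. The same comparison gives $r/2\le\tau(x_-,x_+)\le2r$. Therefore $E(x_-,x_+)=O(\omega)$.

If $\tilde g\in C^s$ with $0<s\le1$, then $\omega=O(r^s)$. If $1<s<2$, we first pass to the coordinates
\[
(x-x_-)^\mu+\tfrac12\Gamma^\mu_{\nu\lambda}(x_-)\,(x-x_-)^\nu(x-x_-)^\lambda ,
\]
in which the first derivatives of the metric vanish at $x_-$. On the scale $r$ this changes displacements by $O(r^2)$ and slopes by $O(r)$. The argument can therefore be repeated, now with $\omega=O(r^s)$, uniformly in $x_-$. We have proved:

\begin{thm}\label{flat}
In a $C^0$ extension, $E(x_-,x_+)\to0$ as both points of a vertical pair tend to the origin. In a $C^s$ extension with $0<s<2$, all vertical pairs in a neighbourhood of the origin satisfy $E(x_-,x_+)\le Cr^s$. In both cases $r/2\le\tau(x_-,x_+)\le 2r$.
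\end{thm}

\subsection{Nearly null diamonds in FRW}

We now compute inside $M$, allowing any real $k$ for later use. Let $\sn$ solve $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Let $x\ll y$ lie at the two ends of a conformal time interval $J=[\alpha,\beta]$ of length $\ell$. Write their comoving distance as $D=\ell-\delta$, where $0<\delta\le\ell$. Put
\begin{equation}\label{F}
U=\int_Ja^2\,\d\zeta,\qquad
S(\zeta)=\frac{\sn(\zeta-\alpha)\,\sn(\beta-\zeta)}{\sn\ell},\qquad
F(J)=\frac6{U^2}\int_Ja^4S\,\d\zeta .
\end{equation}

\paragraph{Duration:}
A curve with conformal speed $v(\zeta)\in[0,1)$ has length $\int_Ja\sqrt{1-v^2}\,\d\zeta$. The duration $\tau$ is the supremum of this integral subject to $\int_Jv\,\d\zeta\ge D$, so it does not involve $k$. The Cauchy--Schwarz inequality and $1-v^2\le2(1-v)$ give, for every $\delta$,
\begin{equation}\label{up}
\tau^2\le2\delta U .
\end{equation}
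Assume now that $\max_Ja\le B\min_Ja$, that $|k|\ell^2\le1$, and that $\delta\le\ell/(2B^2)$. Motion along the spatial geodesic with $v=1-\delta a^2/U$ gives
\begin{equation}\label{low}
\tau^2\ge\delta U\,(2-B^2\delta/\ell).
\end{equation}

\paragraph{Volume:}
Label a point of $\Sigma_k$ by its distances $d_1,d_2$ from the positions of $x$ and $y$. In polar coordinates about the first position, the volume element integrated over the azimuth is $2\pi\sn^2(d_1)\sin\vartheta\,\d\vartheta\,\d d_1$. At fixed $d_1$, the law of cosines gives $\sn(d_2)\,\d d_2=\sn(d_1)\sn(D)\sin\vartheta\,\d\vartheta$. So the volume element is
\begin{equation}\label{bipolar}
2\pi\,\frac{\sn(d_1)\sn(d_2)}{\sn D}\,\d d_1\,\d d_2,\qquad |d_1-d_2|\le D\le d_1+d_2 .
\end{equation}
The slice of the diamond at time $\zeta$ is given by $d_1<\zeta-\alpha$ and $d_2<\beta-\zeta$. Together with $d_1+d_2\ge\ell-\delta$, these inequalities define a triangle of area $\delta^2/2$. On this triangle the fraction in (\ref{bipolar}) equals $S(\zeta)+O(\delta)$.

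The remaining condition $|d_1-d_2|\le D$ is automatic unless $\zeta$ is within $\delta$ of an end of $J$, and there $S=O(\delta)$. Every slice therefore has comoving volume $\pi\delta^2\,[S(\zeta)+O(\delta)]$. We multiply by $a^4$ and integrate. Since $\int_JS\,\d\zeta$ is comparable to $\ell^2$, the bounds (\ref{up}) and (\ref{low}) give
\begin{equation}\label{thin}
\frac{V(x,y)}{\tau(x,y)^4}=F(J)+O(\delta/\ell).
\end{equation}
The implied constant depends only on $B$. No derivative of $a$ has been used.

\paragraph{Every diamond contains a nearly null one:}
Let $3J$ be the interval concentric with $J$ and three times as long. We call $J$ a \emph{$B$-window} if $3J$ lies in the range of $\zeta$, if $|k|\ell^2\le1$, and if $\max_{3J}a\le B\min_{3J}a$.

Let $J$ be a $B$-window, and let $x_-\ll x_+$ be \emph{any} pair at the two ends of $3J$. Shift $\zeta$ so that $3J=[0,3\ell]$. Let $z$ be arc length along a complete spatial geodesic that realizes the distance between the two positions. In the coordinates $(\zeta,z)$ we then have $x_-=(0,0)$ and $x_+=(3\ell,3\ell-\delta_0)$, with $0<\delta_0\le3\ell$. For $0<\theta\le1/(6B^2)$, set $\delta=\theta\delta_0$ and
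\[
x=\Big(\ell,\ \ell-\frac{\delta_0-\delta}2\Big),\qquad
y=\Big(2\ell,\ 2\ell-\frac{\delta_0+\delta}2\Big).
\]
Each of the steps $x_-\to x\to y\to x_+$ takes conformal time $\ell$. In the first and last steps $z$ changes by $\ell-(\delta_0-\delta)/2$, which lies in $(-\ell/2,\ell)$. In the middle step it changes by $\ell-\delta$. Hence $x_-\ll x\ll y\ll x_+$.

Applying (\ref{up}) to the outer pair and (\ref{low}) to the inner pair gives
\[
\tau(x_-,x_+)^2\le6B^2\delta_0U\le6B^2\theta^{-1}\,\tau(x,y)^2 .
\]
Since $\delta/\ell\le3\theta$, equations (\ref{defect}) and (\ref{thin}) now yield
\begin{equation}\label{key}
|F(J)-1|\le C_B\big[\theta+\theta^{-2}E(x_-,x_+)\big].
\end{equation}
The boost of the outer pair, which is encoded in $\delta_0$, has dropped out.

We say that windows $J_j$ \emph{approach the milestone} if the largest value of $t$ on $3J_j$ tends to zero. Given an extension, take for $x_\pm$ the points where the $x^0$-axis crosses the two ends of $3J_j$. These points tend to the origin, so $E\to0$ by Proposition~\ref{flat}. Letting $j\to\infty$ and then $\theta\to0$ in (\ref{key}) proves:

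\begin{thm}\label{crit}
Let $a$ be any smooth positive scale factor. If there is a $C^0$ extension through the milestone, then $F(J_j)\to1$ for every $B$ and every sequence of $B$-windows approaching the milestone.
\end{thm}

\paragraph{Example:}
The flat radiation universe has $a\propto\zeta$. For $J=[(1-q)\zeta_0,(1+q)\zeta_0]$ with $0<q<1/3$, direct integration gives
\[
F(J)=\frac{1+\frac65q^2+\frac3{35}q^4}{(1+\frac13q^2)^2}>1 .
\]
This does not change as $\zeta_0\to0$, so the radiation big bang has no continuous extension.

\paragraph{What $F$ measures:}
Introduce the null affine parameter $u=\int_\alpha^\zeta a^2\d\zeta\in[0,U]$. By (\ref{fried}),
\[
\frac{\d^2}{\d\zeta^2}\Big(\frac1a\Big)+\frac ka=\frac a2\,(\rho+p).
\]
It follows by differentiation that $y_1=a\sn(\zeta-\alpha)$ and $y_2=a\sn(\beta-\zeta)$ solve
\[
\frac{\d^2y}{\d u^2}+Ky=0,\qquad K=\frac{\rho+p}{2a^2},
\]
and that $y_2\,\d y_1/\d u-y_1\,\d y_2/\d u=\sn\ell$. Write $u_<$ and $u_>$ for the smaller and larger of $u$ and $u'$. The Dirichlet Green functions of $-\d^2/\d u^2-K$ and of $-\d^2/\d u^2$ are then
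\[
G(u,u')=\frac{y_1(u_<)\,y_2(u_>)}{\sn\ell},\qquad G_0(u,u')=\frac{u_<(U-u_>)}U .
\]
Their integrals along the diagonal are $U^2F/6$ and $U^2/6$. Integrating the resolvent identity $G-G_0=G_0KG$ along the diagonal, we obtain
\begin{equation}\label{ident}
F(J)-1=\int_J(\rho+p)\,\mathcal N\,\d\zeta,\qquad
\mathcal N(u)=\frac3{U^2}\int_0^UG_0(u,u')\,G(u,u')\,\d u' .
\end{equation}
On a $B$-window the explicit formulae give $G\ge c_BG_0$ with $c_B>0$. Moreover $\int_0^U G_0(u,u')^2\,\d u'=u^2(U-u)^2/(3U)$. So $\mathcal N$ is positive inside $J$, and it is bounded below by a positive multiple of $U$ on the middle third. Using $U=\int_J a\,\d t$ and $\d\zeta=\d t/a$, we conclude:

\begin{thm}\label{comp}
Let $J$ be a $B$-window with cosmic time duration $\Delta t$, and let $J'$ be its middle third. If $\rho+p$ does not change sign on $J$, then
\[
|F(J)-1|\ge c_B\,\Delta t\int_{J'}|\rho+p|\,\d t ,
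\]
where $c_B>0$ depends only on $B$.
\end{thm}

\subsection{Continuous extensions}

Suppose only that $a$ is regularly varying, that is,
\begin{equation}\label{rv}
a(\lambda t)/a(t)\to\lambda^{\eta_0}\quad\hbox{as }t\to0,\hbox{ locally uniformly in }\lambda>0 .
\end{equation}
This covers $a\sim c_0t^{\eta_0}$, allows logarithmic factors, and places no condition on derivatives. Assume that $\eta_0\ne0$ and that a continuous extension exists.

Take any sequence $t_j\to0$. Put $L_j=t_j$ if $k=0$, and $L_j=\min\{t_j,a(t_j)\}$ otherwise. Set $t=t_j+L_j\hat t$ with $0\le\hat t\le1$. Then $g/L_j^2$ is an FRW metric whose scale factor and spatial curvature are
\[
A_j(\hat t)=\frac{a(t_j+L_j\hat t)}{a(t_j)},\qquad k_j=\frac{kL_j^2}{a(t_j)^2}\in[-1,1].
\]
This rescaling preserves both $F$ and the definition of a window. Pass to a subsequence along which $L_j/t_j\to\lambda\in[0,1]$ and $k_j\to\kappa$. By the choice of $L_j$, either $\lambda=1$ or $|\kappa|=1$. By (\ref{rv}), $A_j\to(1+\lambda\hat t)^{\eta_0}$ uniformly. The limiting model has
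\begin{equation}\label{limit}
\tfrac12(\rho+p)=\kappa\,(1+\lambda\hat t)^{-2\eta_0}+\eta_0\lambda^2(1+\lambda\hat t)^{-2}.
\end{equation}

Suppose that (\ref{limit}) is not identically zero. By Proposition~\ref{comp}, the limiting model then has a short window $J$, with $3J$ inside $0<\hat t<1$, on which $F\ne1$. Measure conformal time from $\hat t=0$ in every model. The $A_j$ converge uniformly on $3J$ as functions of conformal time, so by (\ref{F}) their values of $F(J)$ converge to a number other than $1$. This contradicts Proposition~\ref{crit}.

So (\ref{limit}) vanishes identically. This excludes $\lambda=0$, for which $|\kappa|=1$. For $\lambda>0$ and $\eta_0\ne0$ it forces $\eta_0=1$ and $\kappa=-\lambda^2$. The latter means that $k=-1$ and $a(t_j)/t_j\to1$ along the subsequence. Since the original sequence was arbitrary, we have proved:

\begin{thm}\label{main}
Suppose that $a$ satisfies (\ref{rv}) with $\eta_0\ne0$. If there is a $C^0$ extension through the milestone, then $k=-1$ and $a(t)/t\to1$.
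\end{thm}

\subsection{Exact regularity of the remaining milestones}\label{exact}

We return to the series (\ref{series}). Proposition~\ref{main} leaves only the case $\eta_0=0$ and the Milne-like case. Define $\eta_*$ and $s_*$ as in Table~\ref{tab}, and let $c_*$ be the coefficient of $t^{\eta_*}$. Put $s_*=\infty$ if there is no such exponent. A finite $s_*$ is positive and is never an integer.

\paragraph{Existence:}
If $\eta_0=0$ and $s_*<\infty$, then $a$ is a polynomial plus a remainder whose $n$th derivative is $O(t^{s_*-n})$. Continuing the remainder by zero to small negative $t$ gives a $C^{s_*}$ extension.

In the Milne-like case we use the construction of Galloway and Ling~\cite{GL,L1}. Define $T$ by $\d T/T=\d t/a$ and $T/t\to1$. Then $g=\Omega^2m$ with $\Omega=a/T$, on a region inside the future light cone of the origin of Minkowski space. In Minkowski coordinates $X$, the function $\sigma=T^2=-m(X,X)$ is a polynomial.

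Apart from even powers of $t$, the expansion of $\ln(T/t)$ begins with $-c_*t^{2s_*}/(2s_*)$, and that of $a/t$ begins with $c_*t^{2s_*}$. Also, $t^2$ is a polynomial in $\sigma$ up to $O(\sigma^{s_*+1})$. Hence
\begin{equation}\label{Omega}
\Omega=P(\sigma)+c_*\Big(1+\frac1{2s_*}\Big)\sigma^{s_*}+\hbox{higher powers},
\end{equation}
where $P$ is a polynomial with $P(0)=1$. Continuing $\Omega-P$ by zero to small negative $\sigma$ gives a $C^{s_*}$ extension.

If $s_*=\infty$, all derivatives of $a(t)$, or of $\Omega(\sigma)$, have limits at zero, and Borel's lemma gives a smooth extension. It remains to show that for finite $s_*$ no extension, however constructed, is smoother than $C^{s_*}$.

\paragraph{A weakly curved diamond:}
Consider a Minkowski diamond of duration $\tau_0$, and an affine time function $\zeta$ that ranges over an interval of length $\ell$ on it. Let $g=\Omega^2m$, where
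\begin{equation}\label{weak}
\Omega=1+\phi(\zeta)+O(\gamma^2),\qquad|\phi|\le\gamma\ll1,\qquad|\phi''|\ge\mu>0 .
\end{equation}
The $O(\gamma^2)$ term changes $V/\tau^4$ by $O(\gamma^2)$, so we may drop it. Write $\langle\cdot\rangle$ for the uniform average over the interval, and $\langle\cdot\rangle_\diamond$ for the Minkowski volume average over the diamond. Then $V=\tau_0^4\langle\Omega^4\rangle_\diamond$. The straight line and the Cauchy--Schwarz inequality give $\tau_0\langle\Omega\rangle\le\tau\le\tau_0\langle\Omega^2\rangle^{1/2}$. Thus
\[
V/\tau^4=1+4\big(\langle\phi\rangle_\diamond-\langle\phi\rangle\big)+O(\gamma^2).
\]

The diamond is convex and centrally symmetric. By the Brunn--Minkowski inequality, the distribution of $\zeta$ on it is symmetric and decreases away from the midpoint. It is therefore a mixture of uniform distributions on concentric subintervals. Consequently $\langle\psi\rangle_\diamond\le\langle\psi\rangle$ for every convex function $\psi(\zeta)$.

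In its rest frame, the rescaled diamond is $|Y^0|+|\vec Y|<1$, and $\zeta=\hbox{const}+\frac\ell2(Y^0+vY^1)$ with $|v|<1$. Since $\langle(Y^0)^2\rangle_\diamond=1/15$ and $\langle(Y^1)^2\rangle_\diamond=2/15$, the variance of $\zeta$ is at most $\ell^2/20$. The uniform variance is $\ell^2/12$. Taking $\psi=\pm\phi-\mu\zeta^2/2$, with the sign of $\phi''$, gives $|\langle\phi\rangle_\diamond-\langle\phi\rangle|\ge\mu\ell^2/60$. So, for every boost,
\begin{equation}\label{lin}
|V/\tau^4-1|\ge\mu\ell^2/15-O(\gamma^2).
\end{equation}

\paragraph{Optimality for $s_*<2$:}
Suppose there is a $C^s$ extension with $s>s_*$. We may assume $s<2$. Put $b=\min\{1,s_*\}$, so that $2b>s_*$. For small $\epsilon$ we shall find a vertical pair with $r=O(\epsilon)$ for which (\ref{lin}) holds with
\begin{equation}\label{sizes}
\ell\asymp\epsilon,\qquad\mu\asymp\epsilon^{s_*-2},\qquad\gamma\asymp\epsilon^b ,
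\end{equation}
where $\asymp$ denotes equality up to bounded positive factors. This gives $E\ge c\,\epsilon^{s_*}$ with $c>0$. Proposition~\ref{flat} gives $E=O(\epsilon^s)$, which is a contradiction.
\begin{itemize}
\item \emph{Sudden singularities.} Take the points of the $x^0$-axis with $t=\epsilon$ and $t=2\epsilon$. Then $r\le2\tau\le2\epsilon$. Replacing $k$ by $0$ leaves $\tau$ unchanged. By (\ref{bipolar}), and by continuity if $D=0$, it changes $V$ by a factor $1+O(\epsilon^2)$, which is absorbed in $O(\gamma^2)$. Now use conformal time and $\phi=a/c_0-1$. Then
\[
\phi''=\frac a{c_0}\,(a\ddot a+\dot a^2)\sim c_0c_*s_*(s_*-1)\,t^{s_*-2},
\]
and (\ref{sizes}) follows.

\item \emph{Milne-like milestones.} Fix a small $h>0$ and the point $x_\circ=(2h,\vec0)$ of $W_>$. Over a sufficiently small cube about $\vec x=0$, the vertical segments from the graph to height $h$ lie in $I^-(x_\circ)$. Along each segment, $\sigma$ increases from zero to at least some fixed positive value.

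The set $I^-(x_\circ)\cap\{\sigma\le2\epsilon\}$ has volume $O(\epsilon)$. Indeed, $\Omega$ and $X^0$ are bounded on it, and its slices of constant $X^0$ have Euclidean volume at most $4\pi X^0\epsilon$. By Fubini's theorem in the chart, one of the segments crosses from $\sigma=\epsilon$ to $\sigma=2\epsilon$ within a height $r=O(\epsilon)$. Let $x_\pm$ be the crossing points, and let $X_-$ be the Minkowski position of $x_-$.

The Minkowski duration of this pair is also $O(\epsilon)$. The affine time function $\zeta(X)=\epsilon-2m(X_-,X-X_-)$ therefore satisfies
\[
\sigma-\zeta=-m(X-X_-,X-X_-)=O(\epsilon^2)
\]
on the diamond. By (\ref{Omega}), $\Omega(\sigma)=\Omega(\zeta)+O(\epsilon^{b+1})$, and $b+1\ge2b$. So (\ref{weak}) and (\ref{sizes}) hold with $\phi=\Omega-1$.
\end{itemize}

\paragraph{Optimality for $s_*>2$:}
In this range curvature can be used, as in~\cite{NY}; compare also the sharp regularity results for the McVittie horizon in~\cite{Li}. Suppose there is a $C^s$ extension with $s_*<s<\lfloor s_*\rfloor+1$.

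By achronality, the geodesic through the origin with tangent $-\partial_0$ passes from $W_>$ to below the graph. So do all nearby geodesics. Choose a timelike one with conserved spatial momentum $\Pi>0$, and let $\lambda$ be proper time measured from the point where it first meets the graph. If $n$ is its unit tangent, then
\[
\mathcal R=R_{\mu\nu}n^\mu n^\nu=-3\,\frac{\ddot a}a+\frac{2\Pi^2}{a^4}\,(k+\dot a^2-a\ddot a),\qquad
\d\lambda=\frac{a\,\d t}{\sqrt{a^2+\Pi^2}} .
\]
The function $\mathcal R(\lambda)$ is $C^{s-2}$ up to $\lambda=0$, so it equals a polynomial plus $O(\lambda^{s-2})$. We compare this with the series.
\begin{itemize}
\item If $\eta_0=0$, the first non-integer power of $t$ in $\mathcal R$ is
\[
-(3+2\Pi^2/c_0^2)\,(c_*/c_0)\,s_*(s_*-1)\,t^{s_*-2}.
\]
Up to $O(t^{s_*+1})$, $\lambda$ is a polynomial in $t$ with non-zero linear term.
\item In the Milne-like case $\eta_*>5$. The odd powers in $a$ contribute to $k+\dot a^2-a\ddot a$ only even powers of order at least four. The first term of $\mathcal R$ that is not an integer power of $t^2$ is
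\[
2\Pi^2c_*\eta_*(3-\eta_*)\,(t^2)^{s_*-2}.
\]
Up to $O(t^{2s_*+2})$, $\lambda$ is a polynomial in $t^2$ with non-zero linear term.
\end{itemize}
In both cases $\mathcal R$ contains the non-integer power $\lambda^{s_*-2}$ with a non-zero coefficient, which is a contradiction.

\paragraph{Conclusion: Which milestones can be crossed?}
Combining these results with Proposition~\ref{main} gives the full classification.

\begin{thm}\label{class}
A milestone of the form (\ref{series}) admits a $C^0$ extension if and only if either
\begin{itemize}
\item $\eta_0=0$; or
\item $\eta_0=1$, $k=-1$ and $c_0=1$.
\end{itemize}
In these cases it admits a $C^s$ extension if and only if $s\le s_*$, with $s_*$ as in Table~\ref{tab}.
\end{thm}

For example, $a=1+t^{1/2}$ can be continued in $C^{1/2}$, but not with a Lipschitz metric. For $k=-1$, the model $a=t+t^2$ also has $s_*=1/2$. The model $a=t+t^4$, $k=-1$, passes all the curvature tests of~\cite{CV}. Nomura and Yoshida~\cite{NY} showed that it nevertheless has a parallelly propagated curvature singularity, and we now see that its exact regularity is $C^{3/2}$.

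\section{Dynamical analysis}

We now drop both (\ref{series}) and (\ref{rv}), and regard $\rho$ and $p$ as the density and pressure of the matter. No equation of state is assumed. The conditions we need are:
\begin{itemize}
\item the null energy condition (NEC), $\rho+p\ge0$;
\item the strong energy condition (SEC), which is the NEC together with $\rho+3p\ge0$;
\item the dominant energy condition (DEC), $\rho\ge|p|$.
\end{itemize}

\paragraph{NEC:}
Suppose that $\rho+p$ has one sign near the milestone. By Propositions~\ref{crit} and~\ref{comp}, a continuous extension requires
\begin{equation}\label{sat}
\Delta t_j\int_{J_j'}|\rho+p|\,\d t\to0
\end{equation}
along every sequence of $B$-windows approaching the milestone. In this scale-invariant sense, the NEC must become saturated.

Let $a\to0$ or $a\to\infty$ as $t\to0$, and put $N=(H^2+|k|/a^2)^{1/2}$. Assume that, for some constants $c,C>0$ and all small $t$,
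\begin{equation}\label{pinch}
0<cN^2\le|\rho+p|\le CN^2 .
\end{equation}
By (\ref{fried}), $|\dot H|\le(1+C/2)N^2$, so $|\d N^2/\d t|\le(4+C)N^3$. Thus $1/N$ is Lipschitz with constant $L=2+C/2$. Since $|\ln a|$ diverges in finite time, $H$ is unbounded, and therefore $1/N\to0$.

Take $t_j\to0$, and let $3J_j$ correspond to $t_j\le t\le t_j+1/[2LN(t_j)]$. On this interval $\frac23N(t_j)\le N\le2N(t_j)$, so $\int N\,\d t\le1/2$. This integral bounds both the variation of $\ln a$ and $|k|^{1/2}$ times the conformal length. Hence the $J_j$ are $2$-windows approaching the milestone. The durations of $J_j$ and $J_j'$ are comparable to $1/N(t_j)$, so (\ref{pinch}) contradicts (\ref{sat}).

\begin{thm}\label{nec}
A bang, crunch or rip satisfying (\ref{pinch}) has no $C^0$ extension. For $k=0$ or $k=+1$, where $\rho=3N^2$, this applies whenever $\rho>0$ and $w=p/\rho$ is bounded and bounded away from $-1$.
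\end{thm}

\paragraph{SEC:}
Let $a\to0$, let the SEC hold near $t=0$, and suppose that a continuous extension exists. Then $a$ is concave, so $\dot a$ has a limit $v_0\in(0,\infty]$ as $t\to0$. If $v_0$ is finite, then $a\sim v_0t$, and Proposition~\ref{main} gives $k=-1$ and $v_0=1$.

If $v_0=\infty$, we claim that $tH\to0$. Otherwise $t_jH(t_j)\ge c>0$ along some sequence $t_j\to0$. For large $j$, concavity gives on $[t_j/2,t_j]$
\[
\tfrac12a(t_j)\le a\le a(t_j),\qquad H\ge c/t_j,\qquad\rho+p\ge\frac{2(k+\dot a^2)}{a^2}\ge H^2 .
\]
The conformal length of this interval is at most $t_j/a(t_j)$, which tends to zero. Taking the interval as $3J_j$ contradicts (\ref{sat}), and the claim follows.

\paragraph{DEC:}
Now assume the DEC as well. If $v_0=\infty$, then $p\le\rho$ gives $-\dot H\le3H^2+2k/a^2\le4H^2$ for small $t$. Since $1/H=a/\dot a\to0$, integration gives $tH\ge1/4$, which we have just excluded. Hence $k=-1$ and $v_0=1$. Concavity then gives $\dot a\le1$, while $\rho\ge0$ gives $\dot a^2\ge1$. By continuity, $\dot a\equiv1$.

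\begin{thm}\label{sec}
If a big bang or big crunch satisfies the SEC and has a $C^0$ extension, then either $k=-1$ and $\dot a\to1$, or $tH\to0$. If it also satisfies the DEC, then near the milestone the spacetime is exactly the Milne universe, with $k=-1$, $a=t$ and $\rho=p=0$.
\end{thm}

\section{Discussion}

We have obtained three results about four-dimensional FRW spacetimes.
\begin{itemize}
\item For an arbitrary scale factor, a continuous extension forces the explicit quantity $F$ of (\ref{F}) to approach its Minkowski value.
\item For every milestone in the catalogue of~\cite{CV}, we know whether an extension exists and exactly how regular it can be. In particular, power-law big bangs with particle horizons have no continuous extension, for any spatial curvature.
\item Under the SEC and the DEC, every non-vacuum big bang is inextendible as a continuous metric.
\end{itemize}

Any continuous extension has a non-empty past or future boundary~\cite{S1}. A globally hyperbolic spacetime that is future timelike geodesically complete has no future boundary~\cite{GLS}. The flat and open radiation and dust universes therefore have no continuous extension of any kind. The same is true of the closed ones, by Proposition~\ref{main} applied at both ends.

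The non-existence statements also hold when $\Sigma_k$ is replaced by a complete quotient, such as a flat torus. The region $W_>$ is simply connected, so it lifts isometrically to the universal cover, where (B) holds. Applying the localization argument to the projected homotopy, and using uniqueness of lifts, identifies the timelike curves between the lifted tips with those in $W$. Proposition~\ref{flat} then holds with $E$ computed in the cover, and the remaining arguments are unchanged.

We have not classified arbitrary scale factors. The condition in Proposition~\ref{crit} is necessary, and we do not claim that it is sufficient. In particular, we leave open the very slow bangs with $tH\to0$, such as $a=1/|\ln t|$. This example has no expansion of the form (\ref{series}) and violates the DEC.

\begin{thebibliography}{99}
\bibitem{CV} C. Catto\"en and M. Visser, \emph{Cosmological milestones and energy conditions} (2006); see also Class. Quantum Grav. \textbf{22} (2005) 4913.
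\bibitem{FL} L. Fern\'andez-Jambrina and R. Lazkoz, \emph{Classification of cosmological milestones}, Phys. Rev. D \textbf{74} (2006) 064030.
\bibitem{NY} K. Nomura and D. Yoshida, \emph{Past extendibility and initial singularity in Friedmann--Lema\^itre--Robertson--Walker and Bianchi I spacetimes}, arXiv:2105.05642.
\bibitem{S1} J. Sbierski, \emph{The $C^0$-inextendibility of the Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry}, J. Differential Geom. \textbf{108} (2018) 319.
\bibitem{S2} J. Sbierski, \emph{On the proof of the $C^0$-inextendibility of the Schwarzschild spacetime}, J. Phys. Conf. Ser. \textbf{968} (2018) 012012.
\bibitem{GL} G. J. Galloway and E. Ling, \emph{Some remarks on the $C^0$-(in)extendibility of spacetimes}, arXiv:1610.03008.
\bibitem{L1} E. Ling, \emph{The big bang is a coordinate singularity for $k=-1$ inflationary FLRW spacetimes}, arXiv:1810.06789.
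\bibitem{S4} J. Sbierski, \emph{The $C^0$-inextendibility of a class of FLRW spacetimes}, arXiv:2312.07443.
\bibitem{L2} E. Ling, \emph{The $C^0$-inextendibility of some spatially flat FLRW spacetimes}, arXiv:2404.08257.
\bibitem{S3} J. Sbierski, \emph{On holonomy singularities in general relativity and the $C^{0,1}_{\rm loc}$-inextendibility of spacetimes}, arXiv:2007.12049.
\bibitem{GB} M. Graf and M. van den Beld-Serrano, \emph{$C^0$-inextendibility of FLRW spacetimes within a subclass of axisymmetric spacetimes}, arXiv:2409.13799.
\bibitem{CK} P. T. Chru\'sciel and P. Klinger, \emph{The annoying null boundaries}, J. Phys. Conf. Ser. \textbf{968} (2018) 012003.
\bibitem{Mi} B. Miethke, \emph{$C^0$-inextendibility of the Kasner spacetime}, preprint (2024).
\bibitem{Gu} B. E. Gunara, \emph{Future completeness, $C^0$-inextendibility and Cauchy horizons in homogeneous Einstein spacetimes}, arXiv:2609.11979; see also arXiv:2607.14741.
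\bibitem{Le1} P. Le, \emph{Volume-distance-ratio asymptote and spacetime inextendibility}, arXiv:2507.23097.
\bibitem{Le2} P. Le, \emph{Volume-distance-ratio asymptote and spacetime inextendibility for FLRW spacetimes}, arXiv:2508.03263.
\bibitem{Pe} R. Penrose, \emph{Any space-time has a plane wave as a limit}, in \emph{Differential Geometry and Relativity} (Reidel, 1976), p.~271.
\bibitem{GS} G. W. Gibbons and S. N. Solodukhin, \emph{The geometry of small causal diamonds}, arXiv:hep-th/0703098.
\bibitem{BGS} C. Berthiere, G. Gibbons and S. N. Solodukhin, \emph{Comparison theorems for causal diamonds}, arXiv:1507.03619.
\bibitem{Li} Y.-k. Li, \emph{Optimal extension regularity at the McVittie event horizon}, arXiv:2608.19581.
\bibitem{GLS} G. J. Galloway, E. Ling and J. Sbierski, \emph{Timelike completeness as an obstruction to $C^0$-extensions}, Commun. Math. Phys. \textbf{359} (2018) 937.
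\end{thebibliography}
\end{document}
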